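\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}\newcommand{\cO}{\mathcal O}\newcommand{\Qb}{\overline{\Q}}
\newcommand{\rH}{\mathrm H}
\DeclareMathOperator{\Sec}{Sec}\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}\DeclareMathOperator{\SO}{SO}
\newtheorem{thmABC}{Theorem}\renewcommand{\thethmABC}{\Alph{thmABC}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Galois sections and $2$-Selmer groups:\\
the section conjecture for most curves $z^4=f(x)$}
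\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a monic integer polynomial of odd degree at least $7$. For a positive
proportion of such $f$, tending to $100\%$ with the degree, we prove that every
Selmer section of the projective curve $z^4=f(x)$, and of every curve covering it,
comes from a rational point. Combined with the recently announced $p$-adic section
conjecture, this gives Grothendieck's section conjecture for these curves. The proof
uses neither modularity nor the finiteness of a Tate--Shafarevich group. Its main
step is a criterion which recognises a section as geometric from a single $2$-adic
Galois representation.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

For a smooth projective geometrically connected curve $X/\Q$ of genus $\ge2$, let
$\Sec(X/\Q)$ be the set of splittings of
\[
1\to\pi_1(X_{\Qb})\to\pi_1(X)\to G_\Q\to1
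\]
up to conjugation by $\pi_1(X_{\Qb})$. Rational points inject into this set, and
Grothendieck's \emph{Section Conjecture} says that they exhaust it. A section is
called \emph{geometric} if it comes from a rational point. It is called
\emph{Selmer} if at each place $v$ it comes from a local point $x_v\in X(\Q_v)$.

Betts and Stix \cite{BS} showed that, at any given prime $p$, only finitely many
points $x_p$ arise from Selmer sections. It is much harder to show that these points
are rational. For projective curves over number fields which do have a rational
point, the cases known to us all rest on a theorem of Stoll \cite[Theorem~8.6]{Sto}.
It requires a non-constant map to an abelian variety whose Mordell--Weil group is
finite and whose Tate--Shafarevich group has no divisible part at any prime. This
covers the modular curves $X_0(N)$ and $X_1(N)$ and, by Zhou's reduction to modular
curves \cite{Zh} (see also \cite{Ste}), the Fermat curves. For curves with general
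Jacobians the hypothesis on the Tate--Shafarevich group is out of reach. Our purpose
is to prove the conjecture for most members of a large family of this kind.

Let $n=2g+1$. Write $\mathcal F_g$ for the set of polynomials
\[
f=x^n+c_2x^{n-2}+\dots+c_n\in\Z[x]
\]
with discriminant $\Delta\ne0$, ordered by the height $\max|c_k|^{1/k}$. Let $Y=Y_f$
be the smooth projective curve $y^2=f(x)$, let $\infty$ be its point at infinity, and
let $J$ be its Jacobian. We put $Y^\circ=Y\setminus\{y=0\}$, an affine curve which
contains $\infty$.

\begin{defi}
An \emph{even cover} of $Y$ is a smooth projective geometrically connected curve
$X/\Q$ with a non-constant morphism $X\to Y$ whose ramification index is even at
every point above $\{y=0\}$.
\end{defi}

The curves $z^{4m}=f(x)$ are even covers. So is every curve which dominates an even
cover. Our main result is the following.

\begin{thmABC}\label{A}
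For every $g\ge3$ there is a subset $\mathcal G_g\subset\mathcal F_g$ with these
properties.
\begin{enumerate}
\item The lower density of $\mathcal G_g$ is positive, and it tends to $1$ as
$g\to\infty$.
\item If $f\in\mathcal G_g$ and $X$ is any even cover of $Y_f$, then every Selmer
section of $X$ is geometric.
\end{enumerate}
\end{thmABC}

The finite descent locus of $X$ is the set of adelic points attached to Selmer
sections \cite[Theorem~11]{HS}. So Theorem~\ref{A} proves Stoll's conjecture
$X(\mathbb A_\Q)^{\mathrm{f\text{-}cov}}_\bullet=X(\Q)$
\cite[Conjecture~9.1]{Sto} for all these curves.

Theorem~\ref{A} is unconditional. To pass to arbitrary sections we use the section
conjecture for projective curves of genus $\ge2$ over $p$-adic fields, which is the
main theorem of the preprint \cite{OAI}. It enters only in the next statement.

\begin{thmABC}\label{B}
Granting the main theorem of \cite{OAI}, the Section Conjecture holds for every even
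cover of $Y_f$ with $f\in\mathcal G_g$. Moreover, the projective curve $z^4=f(x)$ and
the affine hyperelliptic curve $Y_f^\circ$ each have exactly one conjugacy class of
sections.
\end{thmABC}

The closest earlier result is the theorem of Poonen and Stoll \cite{PS} that
$Y_f(\Q)=\{\infty\}$ for most $f$. Their proof combines the equidistribution of
$2$-Selmer elements, due to Bhargava and Gross \cite{BG}, with McCallum's form of
Chabauty's method. We use it as our first step. Such arguments apply to Selmer
sections (compare \cite{BKL}), and here they determine the local point at $2$.
However, to identify a section by Chabauty's method one would have to repeat the
argument at a set of primes of density $1$, and for general $g$ there are no such
statistics for $p$-Selmer groups with $p$ odd. What is new in this paper is a way to
pass from the single prime $2$ to all the others.

\begin{rmk}
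We do not prove the Section Conjecture in general, nor for the projective curves
$Y_f$ themselves. The family of abelian varieties which we use has monodromy of order
$2$ around $\{y=0\}$, and this is why even covers appear. For results over
transcendental base fields, where quite different methods are available, see
\cite{LW}.
\end{rmk}

\subsection{Method of proof}

As in \cite{LV} and \cite{BS}, we attach Galois representations $V_{\ell,s}$ to a
section $s$ by means of an abelian scheme on $X$. In those papers reducible
representations are the difficult case. We arrange for $V_{2,s}$ to be reducible, and
we show that this forces $s$ to be geometric.

Put $K=\Q(i)$ and $K_2=\Q_2(i)$. Our abelian schemes are \emph{Gaussian}: they carry
an automorphism $[i]$ with $[i]^2=-1$, defined over $K$
(Definition~\ref{gaussian}).

\begin{thmABC}\label{C}
Let $X/\Q$ be a smooth projective geometrically connected curve of genus $\ge2$. Let
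$A\to X$ be a Gaussian abelian scheme of relative dimension $2g+1\ge5$ whose
geometric generic fibre contains no $[i]$-stable elliptic curve, and let $s$ be a
Selmer section. Suppose that there is an exact sequence
\[
0\to V_2E\to V_{2,s}\to W\to0,
\]
compatible with $G_\Q$ and $[i]$, where $E/\Q$ is a Gaussian elliptic curve. Suppose
also that the Zariski closure of the image of $G_K$ acting on $\Hom_{K_2}(V_2E,W)$
has identity component $\GL_{2g}$ or $\GSp_{2g}$ over $\overline K_2$. Then $s$ is
geometric.
\end{thmABC}

\subsubsection{From one prime to all primes}
The $V_{\ell,s}$ form a compatible system, but they are not known to come from an
abelian variety. We nevertheless show that $V_\ell E$ splits off for every $\ell$, and
that it splits off integrally for almost all $\ell$. For this we adapt Faltings'
determinant argument \cite{Fa}, together with a zero weight argument of the kind
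studied by B\"ockle and Hui \cite{BoH}. At $\ell=p$, Serre--Tate theory then produces
an elliptic curve in the fibre of $A$ at $x_p$, of degree independent of $p$. So the
$x_p$ lie in a fixed finite subscheme for a set of primes of density $1$, and a
theorem of Stoll applies.

\subsubsection{Forcing reducibility}
We apply Theorem~\ref{C} to the Jacobians of the curves $w^2=y\,u\,f(x-u^2)$, where
$(x,y)\in Y^\circ$. This is a hypergeometric family in the sense of \cite{DM}. Its
fibre at $\infty$ has an elliptic factor. We try to deform the corresponding line from
$\infty$ to $s$, one power of $1+i$ at a time. That vanishing of a Selmer group forces
reducibility is a familiar principle (see \cite[Chapter~1]{BC}). The point of this
particular family is that every obstruction lies in $\rH^1(\Q,J[2])$. The
obstructions are therefore controlled by the orbit counts of \cite{BG}.

\subsection{Overview of sections}
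Section~\ref{s:prelim} collects preliminaries, and Section~\ref{s:criterion} proves
Theorem~\ref{C}. Section~\ref{s:family} constructs the family.
Section~\ref{s:reducible} defines $\mathcal G_g$ and proves Theorem~\ref{A}(2) and
Theorem~\ref{B}. Section~\ref{s:density} proves Theorem~\ref{A}(1).

\section{Preliminaries: sections and Gaussian abelian schemes}\label{s:prelim}

For each prime $p$ we fix a decomposition group $G_p\subset G_\Q$, with inertia group
$I_p$ and arithmetic Frobenius $F_p$. The cyclotomic character is denoted by $\chi$.
We write $\cO=\Z_2[i]$ and $\lambda=1+i$.

A \emph{neighbourhood} of a section $s$ is the finite \'etale cover attached to an
open subgroup of $\pi_1(X)$ containing the image of $s$. The section comes from a
rational point $x$ precisely when $x$ lifts to a compatible system of rational points
on the neighbourhoods \cite[Proposition~2.8]{Tam}. This holds for affine curves too.

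\begin{lem}\label{stoll}
Let $s$ be a Selmer section of a projective curve $X$ of genus $\ge2$, and let
$Z\subset X$ be a finite subscheme. If $x_p\in Z(\Q_p)$ for a set of primes of density
$1$, then $s$ is geometric.
\end{lem}

\begin{proof}
By \cite[Theorem~8.2]{Sto}, an adelic point of a curve of positive genus is rational
if it survives finite descent and lies in a finite subscheme at a set of places of
density $1$. Now $s$ is a Selmer section of each neighbourhood $X'$, with local points
above the $x_p$. Hence the preimage of $Z$ in $X'$ has a rational point. These finite
non-empty sets of rational points have a non-empty inverse limit.
\end{proof}

\begin{defi}\label{gaussian}
A \emph{Gaussian abelian scheme} over a $\Q$-scheme $S$ is a principally polarised
abelian scheme $A\to S$ together with an automorphism $[i]$ of the polarised abelian
scheme $A_K$, such that $[i]^2=-1$ and the Galois conjugate of $[i]$ is $-[i]$.
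\end{defi}

Let $A\to X$ be Gaussian and let $s$ be a Selmer section. Restricting the
$\pi_1(X)$-module $T_\ell A$ along $s$ gives a $G_\Q$-module $T_{\ell,s}$, and we put
$V_{\ell,s}=T_{\ell,s}\otimes\Q$. The module $T_{\ell,s}$ is free over
$\Z[i]\otimes\Z_\ell$ with a semilinear Galois action. It carries a perfect
alternating pairing to $\Z_\ell(1)$ which is invariant under $[i]$.

As in \cite[Proposition~7.2]{BS}, we have $T_{\ell,s}|_{G_p}\cong T_\ell A_{x_p}$ for
all $\ell$ and $p$, compatibly with these structures. Since $X$ is proper, $A_{x_p}$
has good reduction for almost all $p$. For such $p$, the characteristic polynomial
$P_p$ of $F_p$ on $V_{\ell,s}$ lies in $\Z[t]$ and does not depend on $\ell\ne p$. Its
roots have absolute value $\sqrt p$. If $p\equiv1\bmod4$, then the
$K\otimes\Q_\ell$-linear characteristic polynomial of $F_p$ likewise lies in $K[t]$
and does not depend on $\ell\ne p$.

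\section{Sections with an elliptic constituent}\label{s:criterion}

In this section we prove Theorem~\ref{C}. We keep its hypotheses and drop $s$ from the
notation. If $V_2E$ were isotropic, then $V_2/(V_2E)^\perp$ would be a quotient of $W$
of $K_2$-dimension $1$, whereas $W$ is irreducible. So $V_2=V_2E\oplus W$ is an
orthogonal sum. Accordingly $P_p=P_{E,p}Q_p$ in $\Z[t]$ for almost all $p$.

\subsection{Generic Frobenius elements}

\begin{lem}\label{generic}
The following hold for a set of primes $p$ of density $1$.
\begin{enumerate}
\item[(a)] The polynomials $P_{E,p}$ and $Q_p$ are coprime.
\item[(b)] If $p\equiv3\bmod4$, then $Q_p=\prod_{j=1}^g(t^2-pu_j)(t^2-p/u_j)$, and no
product $\prod u_j^{e_j}$ with $e_j\in\{0,\pm1\}$ not all zero is a root of unity.
\item[(c)] If $p\equiv1\bmod4$, and $\alpha_1,\dots,\alpha_{2g}$ are the eigenvalues
of $F_p$ on $\Hom_{K_2}(V_2E,W)$, then no product of the $\alpha_j$ over a non-empty
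set of indices is a root of unity.
\end{enumerate}
\end{lem}

\begin{proof}
Let $H$ be the Zariski closure of the image of $G_\Q$ in
$\GSp(V_2\otimes_{\Q_2}\Qb_2)$, and let $\nu$ be the similitude character. The numbers
in (b) and (c) are algebraic of bounded degree, so only finitely many roots of unity
can occur. Each condition is therefore a Zariski-open, conjugation-invariant condition
on $F_p\in H$, with $p$ read as $\nu(F_p)$. By Chebotarev's theorem in the form
\cite[Theorem~3]{Raj}, it is enough to satisfy it at one point of each relevant
component of $H$.

Let $W_\pm$ be the eigenspaces of $[i]$ in $W\otimes_{\Q_2}\Qb_2$. The derived group
$H'$ of $H^\circ$ acts trivially on $V_2E$. It acts on $W_+$ as $\SL_{2g}$ or
$\Sp_{2g}$, and on $W_-$ by the dual representation. Each component of $H$ contains an
element $h_0$ preserving a pinning of $H'$. Pinned automorphisms have order at most
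$2$, so $h_0^2$ acts on $W_\pm$ by scalars $c_\pm$. Moreover $h_0$ centralises a torus
in $H'$ whose elements $\theta$ have eigenvalues
$\theta_1^{\pm1},\dots,\theta_g^{\pm1}$ on $W_+$, the $\theta_j$ being arbitrary.

For $h=h_0\theta$, the eigenvalues of $h^2$ on $W_+$ are the $c_+\theta_j^{\pm2}$, and
similarly on $W_-$. Its eigenvalues on $V_2E$ do not depend on $\theta$. So a general
$\theta$ gives (a).

If $h_0$ anticommutes with $[i]$, then $h$ exchanges $W_+$ and $W_-$. Its
characteristic polynomial on $W$ is then $\det(t^2-h^2\mid W_+)$. Since $h$ is a
similitude, the eigenvalues of $h^2/\nu(h)$ are stable under inversion. This forces
$c_+=\pm\nu(h_0)$, and a general $\theta$ gives (b).

Finally, $H^\circ$ induces all scalars on $\Hom_{K_2}(V_2E,W)\otimes\overline K_2$.
Multiplying any element by a general scalar gives (c).
\end{proof}

\subsection{Splitting at every prime}

\begin{lem}\label{anisotropic}
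For every $\ell$, the space $V_\ell$ has no non-zero isotropic subspace stable under
$G_\Q$ and $[i]$. For almost all $\ell$, the same holds for $T_\ell/\ell$.
\end{lem}

\begin{proof}
Choose $p\equiv3\bmod4$ as in Lemma~\ref{generic}(b). As $F_p$ anticommutes with
$[i]$, we have $P_{E,p}=t^2+p$. Hence $P_p$ is separable. Call a non-empty set $I$ of
its roots \emph{isotropic} if $I=-I$ and $I\cap(p/I)=\emptyset$. Such a set does not
contain $\pm\sqrt{-p}$. The product of its elements is therefore
\[
\beta_I=\pm p^{\#I/2}\prod u_j^{e_j},
\]
with $e_j\in\{0,\pm1\}$ not all zero. Since $|u_j|=1$, condition (b) gives
\begin{equation}\label{norelation}
\beta_I^N\ne p^{kN}\qquad\text{for all }N\ge1\text{ and }k\in\Z.
\end{equation}

Let $U\ne0$ be a stable isotropic subspace of $V_\ell$, and take $p\ne\ell$. The
eigenvalues of $F_p$ on $U$ form an isotropic set, because $U$ is $[i]$-stable and
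$V_\ell/U^\perp\cong U^\vee(1)$. But $\det U$ is a Hodge--Tate character of $G_\Q$, so
it is a power of $\chi$ times a character of finite order. This contradicts
\eqref{norelation}.

Now fix $p$, let $\ell$ be large, and let $U\ne0$ be a stable isotropic subspace of
$T_\ell/\ell$. By semistable reduction there is an $N$, depending only on $g$, such
that $N$th powers in $I_q$ act unipotently on $T_\ell$ for all $q\ne\ell$. At $\ell$,
the module $U$ extends to a finite flat group scheme. So $\det U|_{I_\ell}=\chi^k$ with
$0\le k\le\dim U$, by \cite[Th\'eor\`eme~4.1.1]{Ray}. The character
$(\det U)^N\chi^{-kN}$ is unramified at all primes, hence trivial.

It follows that $\beta_I^N\equiv p^{kN}$ modulo a prime above $\ell$, for some
isotropic $I$. There are finitely many pairs $(I,k)$, so \eqref{norelation} bounds
$\ell$.
\end{proof}

\begin{lem}\label{spread}
For every $\ell$, there is an $[i]$-stable subrepresentation $V'_\ell\subset V_\ell$
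isomorphic to $V_\ell E$.
\end{lem}

\begin{proof}
By Lemma~\ref{anisotropic}, every subspace stable under $G_\Q$ and $[i]$ has an
orthogonal complement. Hence $V_\ell$ is semisimple as a representation of $G_K$. Put
$D=\Hom_{K\otimes\Q_\ell}(V_\ell E,V_\ell)$, and let $\overline D$ be its base change
along any algebra homomorphism $K\otimes\Q_\ell\to\Qb_\ell$. Let $\Gamma$ be the
Zariski closure of the image of $G_K$ in $\GL(\overline D)$. It is reductive.

By compatibility with $\ell=2$, the eigenvalues of $F_p$ on $\overline D$ are
$1,\alpha_1,\dots,\alpha_{2g}$ for almost all $p\equiv1\bmod4$. So every element of
$\Gamma$ has $1$ as an eigenvalue. Thus $0$ is a weight of a maximal torus. In
particular, the subspace $U\subset\overline D$ fixed by the connected centre of
$\Gamma^\circ$ is non-zero.

The subspace $U$ is $\Gamma$-stable, and $\det U$ has finite order. By
Lemma~\ref{generic}(c), none of the $\alpha_j$ can occur on $U$ when $p$ is generic.
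Hence $U$ is a line on which $G_K$ acts trivially, and $U=\overline D{}^{G_K}$.

So $D^{G_K}$ is free of rank $1$ over $K\otimes\Q_\ell$. By Galois descent it has a
generator fixed by $G_\Q$, and we take $V'_\ell$ to be the image of this generator.
\end{proof}

By Lemma~\ref{anisotropic}, the pairing on $T'_\ell=T_\ell\cap V'_\ell$ is
$\ell^{a_\ell}$ times a perfect pairing, for some $a_\ell\ge0$. If $a_\ell>0$, then
$T'_\ell/\ell$ is a stable isotropic subspace of $T_\ell/\ell$. Hence $a_\ell=0$ for
almost all $\ell$, and we may define an integer
\[
d=\prod_\ell\ell^{a_\ell}.
\]

\subsection{Elliptic curves in the local fibres}

\begin{lem}\label{lift}
For a set of primes $p$ of density $1$, the abelian variety $A_{x_p}$ contains an
$[i]$-stable elliptic curve on which the polarisation has degree $d$, that is, on
which it is $d$ times the principal one.
\end{lem}

\begin{proof}
Take $p$ as in Lemma~\ref{generic}(a), of good reduction for $E$ and $A_{x_p}$. Let
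$\pi$ be the Frobenius endomorphism of the reduction of $A_{x_p}$. Let $e\in\Q[\pi]$
be the idempotent which cuts out the factor $P_{E,p}$ of $P_p$. Then $eV_\ell=V'_\ell$
for $\ell\ne p$.

By Tate's theorem \cite[Theorem~4]{Tat}, the decomposition
$V_p=V'_p\oplus V'^{\perp}_p$ gives an isogeny decomposition of the $p$-divisible
group of $A_{x_p}$ over $\Z_p$. The first factor is isogenous to $E[p^\infty]$. On the
Dieudonn\'e modules of the two factors, $\pi$ therefore has characteristic polynomials
$P_{E,p}$ and $Q_p$. So the projector onto the first factor reduces to $e$.

By the Serre--Tate theorem and Grothendieck's existence theorem, a non-zero multiple
of $e$ lifts to an endomorphism of $A_{x_p}$. Its image $B$ satisfies
$T_\ell B=T'_\ell$ for every $\ell$. So $B$ is an elliptic curve of the required kind.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
An $[i]$-stable elliptic curve of degree $d$ in a fibre of $A$ is the image of its
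norm endomorphism $\varepsilon$. This endomorphism is symmetric, commutes with $[i]$,
has trace $2d$, and satisfies $\varepsilon^2=d\varepsilon$. Conversely, the image of
any such $\varepsilon$ is an $[i]$-stable elliptic curve.

These endomorphisms have bounded Rosati norm, so they are parametrised by a scheme
finite over $X_K$. By hypothesis its image $Z$ in $X$ misses the generic point, so $Z$
is finite. Now apply Lemmas~\ref{lift} and~\ref{stoll}.
\end{proof}

\section{A hypergeometric family}\label{s:family}

Let $f\in\mathcal F_g$ have roots $a_1,\dots,a_n$. For
$(x,y)\in Y^\circ\setminus\{\infty\}$, the equation
\begin{equation}\label{family}
w^2=y\,u\,f(x-u^2)
\end{equation}
defines a smooth hyperelliptic curve of genus $n$. It has the automorphism
$[i](u,w)=(-u,iw)$. The Jacobians of these curves form a Gaussian abelian scheme $A$.
Let $E_0$ be the Gaussian elliptic curve $w^2=u-u^3$.

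\begin{prop}\label{geometry}
\leavevmode
\begin{enumerate}
\item The abelian scheme $A$ extends over $Y^\circ$. As $\cO$-modules with
$G_\Q$-action,
\[
T_2A_\infty=T_2E_0\oplus(T_2J\otimes\cO).
\]
\item The pullback of $A$ to an even cover $X$ extends over all of $X$.
\item The local system $T_2A/\lambda$ is pulled back from $\operatorname{Spec}\Q$. It
is the permutation module $\F_2^n=\F_2\oplus J[2]$ on the roots of $f$.
\item If $J$ does not have potentially good reduction everywhere, then the geometric
generic fibre of $A$ contains no $[i]$-stable elliptic curve.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose that models of a curve of genus $n$ over a discrete valuation ring exhibit
distinct components of the special fibre whose genera add up to $n$. Then the Jacobian
has good reduction, and its reduction is the product of the Jacobians of those
components. We use this for (1) and (2).

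(1) Choose a formal parameter $\eta$ at $\infty$ with $x=\eta^{-2}$ and
$y\in\eta^{-n}(1+\eta\Q[[\eta]])$. Since $3n+1$ is even, rescaling $u$ and $w$ turns
\eqref{family} into
\[
w^2=u\prod_j(1-u^2-a_j\eta^2).
\]
At $\eta=0$ this has normalisation $E_0$. The substitution $1-u^2=\eta^2t$,
$w=\eta^nw_1$ gives $w_1^2=uf(t)$. At $\eta=0$ we have $u=\pm1$, and we obtain the two
curves $w_1^2=\pm f(t)$. They are exchanged by $[i]$. The three genera add up to
$1+2g=n$, and (1) follows.

(2) At a geometric point of $X$ above $(a_j,0)$, we can write $y=\zeta^2$ in the
completed local ring. Then $x-a_j$ is $\zeta^4$ times a unit. Absorbing $\zeta$ into
$w$, the curve becomes $w^2=u\prod_k(x-a_k-u^2)$. Its reduction has geometric genus
$n-1$. The substitution $u=\zeta^2u_1$, $w=\zeta^3w_1$ gives a further component, of
genus $1$.

(3) Multiplication by $\lambda$ identifies $T_2A/\lambda$ with the invariants of $[i]$
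in $A[2]$. A basis for these is given by the $n$ pairs of Weierstrass points
$u=\pm\sqrt{x-a_j}$.

(4) The question is geometric, so we may drop the factor $y$. With $t=x-u^2$, the curve
becomes $w^4=f(t)^2(x-t)$ over $\Qb(x)$. Each $[i]$-eigenspace in its first cohomology
is the middle convolution of the rank one local system of $\sqrt f$ with a Kummer sheaf
of order $4$. It is irreducible by \cite[Theorem~3.3.3]{Ka}.

An $[i]$-stable elliptic curve is geometrically isomorphic to $E_0$. The sum of all
elliptic curves isogenous to $E_0$ in the geometric generic fibre is $[i]$-stable and
defined over $\Qb(x)$. So if it is non-zero, it is the whole fibre. Specialising to
$\infty$, we would find that $J_{\Qb}$ is isogenous to a power of $E_0$. Then $J$ would
have potentially good reduction everywhere.
\end{proof}

Let $p$ be an odd prime with $p^2\nmid\Delta$. The standard model $\mathcal Y/\Z_p$ of
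$Y$ is then regular. Its special fibre is geometrically integral, with one node if
$p\mid\Delta$ and none otherwise. The complement $\mathcal Y^\circ$ of $\{y=0\}$ is
smooth over $\Z_p$.

\begin{lem}\label{inertia}
For such $p$, let $P\in\mathcal Y^\circ(\Z_p)$. If $p\nmid\Delta$, then $T_2A_P$ is
unramified. If $p\mid\Delta$, then $I_p$ acts through its procyclic pro-$2$ quotient.
A generator $\tau$ acts unipotently, $\tau-1$ has rank $1$ over $\cO$, and $\tau$ acts
modulo $\lambda$ as a transposition.
\end{lem}

\begin{proof}
For $P=\infty$ this follows from Proposition~\ref{geometry} and the Picard--Lefschetz
formula for $J$. So it suffices to show that the $\cO[I_p]$-module $A_P[2^k]$ does not
depend on $P$.

Over $\Q_p^{\mathrm{nr}}$, the monodromy group of $A[2^k]$ is a $2$-group by
Proposition~\ref{geometry}(3). Let $e$ be its order. By Abhyankar's lemma and purity,
$A[2^k]$ extends to a finite \'etale $\cO$-module scheme over
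$\mathcal Y^\circ\otimes\Z_p^{\mathrm{nr}}[p^{1/e}]$. The group $\mu_e$ acts on this
scheme, and it acts trivially on the special fibre of the base. We obtain a local
system of $\cO[\mu_e]$-modules on that connected special fibre. Its stalk at the
reduction of $P$ is $A_P[2^k]$ with its inertia action.
\end{proof}

\section{Reducibility for Selmer sections}\label{s:reducible}

\subsection{The set $\mathcal G_g$}

We call a class in $\rH^1(\Q_v,J[2])$ \emph{Kummer} if it comes from $J(\Q_v)$. If $p$
is odd and $p^2\nmid\Delta$, then the N\'eron model of $J$ at $p$ has connected special
fibre. In that case the Kummer classes are the unramified ones.

We recall the set-up of \cite[\S6]{PS}. Embed $Y$ in $J$ using $\infty$. Choose
coordinates so that $\log\colon J(\Q_2)\to\Z_2^g$ is onto. It induces a map
$\sigma\colon\Sel_2(J)\to\F_2^g$. Let $I(f)\subset\F_2^g\setminus\{0\}$ be the set of
reductions of primitive vectors proportional to $\log P$, for non-torsion
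$P\in Y(\Q_2)$.

Next, consider the Galois module
\[
M=\Hom_\cO(T_2E_0,\,T_2J\otimes\cO).
\]
We have $\lambda^kM/\lambda^{k+1}M=J[2]$ for all $k$. Define
\[
L_k=\ker\bigl(\rH^1(\Q_2,J[2])\to\rH^1(\Q_2,M[\tfrac12]/\lambda^{k+1}M)\bigr).
\]
Multiplication by $2$ shows that $L_k$ depends only on $k\bmod2$. Let
$R_k\subset\rH^1(\Q,J[2])$ be the group of classes which lie in $L_k$ at $2$ and are
Kummer at every odd prime $p$ with $p^2\nmid\Delta$.

\begin{defi}
The set $\mathcal G_g$ consists of those $f\in\mathcal F_g$ which satisfy the
following conditions.
\begin{enumerate}
\item[(G)] The Galois group of $f$ is $S_n$, and some odd prime divides $\Delta$
exactly once.
\item[(C)] No non-zero element of $\Sel_2(J)$ is mapped by $\sigma$ into
$I(f)\cup\{0\}$, and $\infty$ is the only point of odd order in $Y(\Q_2)$.
\item[(R)] $R_0=R_1=0$.
\end{enumerate}
\end{defi}

For the rest of this section we fix $f\in\mathcal G_g$, an even cover $X$, and a Selmer
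section $s$ of $X$. Let $y_p\in Y(\Q_p)$ be the image of $x_p$, and put $T=T_{2,s}$.

\subsection{The local points}

\begin{lem}\label{chabauty}
We have $y_2=\infty$. For odd $p$ with $p^2\nmid\Delta$ we have
$y_p\in\mathcal Y^\circ(\Z_p)$. Also $Y(\Q)=\{\infty\}$.
\end{lem}

\begin{proof}
We follow \cite[Proposition~6.2]{PS}. Let $S\subset\rH^1(\Q,T_2J)$ be the group of
classes which come from $J(\Q_v)$ at every place $v$. The image of $s$ in $\pi_1(J)$
defines a class $\xi\in S$, whose restriction at $p$ is the class of $y_p$. The
quotient of $\rH^1(\Q_v,T_2J)$ by the classes of points is $T_2\rH^1(\Q_v,J)$, which is
torsion-free. Hence $S/2S$ injects into $\Sel_2(J)$.

Suppose $\xi\ne0$. Then $\xi=2^k\xi'$, where $\xi'\in S$ has non-zero image
$\bar\xi'\in\Sel_2(J)$. By (C) we have $\sigma(\bar\xi')\ne0$. The equation
$\log y_2=2^k\log\xi'$ then shows that $\sigma(\bar\xi')\in I(f)$, contrary to (C).

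So $\xi=0$, and each $y_p$ is divisible in $J(\Q_p)$ by every power of $2$. Thus $y_2$
has odd order, so it equals $\infty$. The same argument applies to the section of any
rational point of $Y$.

Now let $p$ be odd with $p^2\nmid\Delta$. As $\mathcal Y$ is regular, $y_p$ reduces to a
smooth point. Its class in the finite group $\operatorname{Pic}^0(\mathcal Y_{\F_p})$
has odd order. The smooth points with $y=0$ have order $2$, so $y_p$ does not reduce to
one of them.
\end{proof}

\subsection{A stable line}

By a \emph{line} in a free module we mean a free direct summand of rank $1$.

\begin{prop}\label{line}
There is a $G_\Q$-stable $\cO$-line $\Lambda\subset T$ which reduces to the summand
$\F_2$ of $T/\lambda=\F_2\oplus J[2]$.
\end{prop}

\begin{proof}
Let $\Lambda_k\subset T/\lambda^k$ be a stable line lifting $\Lambda_1=\F_2$. The lines
in $T/\lambda^{k+1}$ which lift $\Lambda_k$ form a Galois-equivariant torsor under
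$\Hom(\F_2,J[2])=J[2]$. Let $\beta\in\rH^1(\Q,J[2])$ be its class. We claim that
$\beta\in R_k$. Granting this, $\beta=0$ by (R), so $\Lambda_k$ has a stable lift. The
proposition then follows on passing to the limit.

\emph{At the prime $2$.} Since $y_2=\infty$, we have
$T|_{G_2}=T_2E_0\oplus(T_2J\otimes\cO)$. Modulo $\lambda$ this is the decomposition
$\F_2\oplus J[2]$. Indeed, both are decompositions of $T_2A_\infty/\lambda$ as a
$G_\Q$-module, and $J[2]$ is absolutely irreducible by (G).

The lines in $T/\lambda^j$ lifting $\Lambda_1$ are therefore the graphs of the elements
of $\lambda M/\lambda^jM$, compatibly with $G_2$. So our torsor is the fibre of
$M/\lambda^{k+1}\to M/\lambda^k$ over an invariant element. Its class dies in
$\rH^1(\Q_2,M/\lambda^{k+1})$, and hence lies in $L_k$.

\emph{At an odd prime $p$ with $p^2\nmid\Delta$.} By Lemma~\ref{chabauty} we may apply
Lemma~\ref{inertia}. If $p\nmid\Delta$, then $\beta$ is unramified at $p$. Otherwise,
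write $\tau(b)=b+\phi(b)r$ with $r\in T$ and $\phi\in\Hom_\cO(T,\cO)$. The reduction
$\bar r$ is the sum of two basis vectors of $\F_2^n$. So $\bar r\notin\Lambda_1$, and
$\bar r$ spans $(\tau-1)J[2]$.

Let $b\in T$ lift a generator of $\Lambda_k$. Since $\Lambda_k$ is stable, we have
$\phi(b)\in\lambda^k\cO$. The cocycle attached to the lift $\cO b$ therefore sends
$\tau$ into $\F_2\bar r=(\tau-1)J[2]$. So $\beta$ is trivial on $I_p$. In both cases
$\beta$ is Kummer at $p$, which proves the claim.
\end{proof}

\subsection{Proofs of Theorem~\ref{A}(2) and Theorem~\ref{B}}

\begin{proof}[Proof of Theorem~\ref{A}(2)]
We check the hypotheses of Theorem~\ref{C}. Let $p_0$ be an odd prime dividing $\Delta$
exactly once. Then $J$ is semistable of toric rank $1$ at $p_0$, so
Proposition~\ref{geometry}(4) applies.

At $2$, the line $\Lambda$ projects isomorphically onto $T_2E_0$. So $G_K$ acts on
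$\Hom_\cO(T_2E_0,\Lambda)$ by a character which is trivial at the prime above $2$. At
the other primes its inertial image is finite, hence contained in $\mu_4$. As $K$ has
class number $1$, the character takes values in $\mu_4$.

Choose a basis of $\Hom_\cO(T_2E_0,\Lambda)[\frac12]$ fixed by a complex conjugation.
In this basis $G_\Q$ acts through a $\mu_4$-valued cocycle. The corresponding quartic
twist $E$ of $E_0$ is a Gaussian elliptic curve with $V_2E\cong\Lambda[\frac12]$.

Put $W=(T/\Lambda)[\frac12]$. The generator $\tau$ of inertia at $p_0$ acts trivially
on $\Lambda$ and as a transvection on $W$. Its $G_\Q$-conjugates are unipotent, so the
group they generate has connected Zariski closure. Modulo $\lambda$ this group acts on
$J[2]$ through all of $S_n$, so it acts absolutely irreducibly on $W$. A connected
irreducible subgroup of $\SL_{2g}$ which contains a transvection is $\SL_{2g}$ or
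$\Sp_{2g}$ \cite[Proposition~6.4]{BH}. This subgroup is normal in the Zariski closure
of the image of $G_K$.

It remains to see that the determinant of $\Hom_{K_2}(V_2E,W)$ has infinite order. On
$G_{K_2}$ it equals $\chi^g\psi^{-2g}$, where $\psi$ is the character of $T_2E_0$. This
has Hodge--Tate weights $\pm g\ne0$. Hence Theorem~\ref{C} applies, and $s$ is
geometric.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
By \cite{OAI} and the real section conjecture \cite[Corollary~3.13]{Mo}, every section
of an even cover is Selmer. It is then geometric by Theorem~\ref{A}(2). The curve
$z^4=f(x)$ has exactly one point above $\infty$, and $Y(\Q)=\{\infty\}$, so it has
exactly one class of sections.

Now let $s$ be a section of $Y^\circ$. Every sufficiently small neighbourhood of $s$
geometrically dominates the cover with group $\rH_1(Y^\circ_{\Qb},\F_2)$. Its
compactification is therefore an even cover. This compactification has a section, and
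hence a rational point, which must lie above $\infty$. Passing to the inverse limit of
these finite non-empty sets shows that $s$ comes from $\infty$.
\end{proof}

\section{The density of $\mathcal G_g$}\label{s:density}

Put $b_v=\#J(\Q_v)[2]$. If $f$ has $2m+1$ real roots, then $b_\infty=2^{g+m}$. The
standard local orders are as follows.
\[
\begin{array}{c|ccc}
v&\text{odd prime}&2&\infty\\ \hline
\#\rH^1(\Q_v,J[2])&b_v^2&2^{2g}b_2^2&2^{2m}\\
\#\{\text{Kummer classes}\}&b_v&2^gb_2&2^m
\end{array}
\]

Let $\Sigma$ be a finite set of places containing $2$ and $\infty$. A \emph{box} is a
subset of $\mathcal F_g$ defined by fixing $m$ and, for each prime $p\in\Sigma$, a
residue class of $f$ modulo a power of $p$. We take these classes so small that
$\Delta$ does not vanish on them, and that the $G_p$-module $J[2]$ and its Kummer
classes are constant on them. Averages are understood as upper limits. They are taken
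over irreducible $f$, which have density $1$.

\subsection{Counting cohomology classes}

Let $G$ be the split group $\SO_n$, acting on the space $\mathbf V$ of traceless
self-adjoint operators. An operator with characteristic polynomial $f$ has stabiliser
$J[2]$. Over a field $k$ of characteristic $0$, the orbits of such operators correspond
to the kernel of $\rH^1(k,J[2])\to\rH^1(k,G)$. We call the classes in this kernel
\emph{split}. Kummer classes are split \cite[\S\S4--5]{BG}.

\begin{prop}[after Bhargava and Gross]\label{count}
Fix a box, and a split class $\alpha_v\in\rH^1(\Q_v,J[2])$ for each $v\in\Sigma$.
Consider the non-zero classes in $\rH^1(\Q,J[2])$ which equal $\alpha_v$ at each
$v\in\Sigma$ and are Kummer elsewhere. Their average number over the box is at most
$2\prod_{v\in\Sigma}b_v^{-1}$.
\end{prop}

\begin{proof}
The upper bound proved in \cite[\S\S10--12]{BG} has the following form. At each place
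$v$, prescribe a set of $G(\Q_v)$-orbits which is locally constant in $f$, and which
consists of the Kummer orbits for almost all $v$. Assume that at each prime $p$ the
prescribed orbits meet $\mathbf V(\Z_p)$. Then the average number of rational orbits
obeying these conditions, other than the orbit of the zero class, is at most
\[
2\prod_v\Bigl(\text{the mean of }\#\{\text{prescribed orbits at }v\}/b_v\Bigr).
\]
The factor $2$ is the Tamagawa number of $G$. In \cite[Theorems~11.1 and~12.4]{BG} this
is applied to sets of Kummer orbits. Being Kummer is needed there to supply integral
representatives \cite[\S8]{BG}. So we have to supply them for the $\alpha_p$.

The characteristic polynomial map on $\mathbf V$ is smooth where $\Delta\ne0$. As $f$
runs through a compact residue class, the orbits $\alpha_p$ therefore have
representatives in a compact subset of $\mathbf V(\Q_p)$. Multiply all operators by
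$N^2$, for a suitable integer $N$ supported on $\Sigma$. This makes those
representatives integral. It replaces $f$ by $N^{2n}f(x/N^2)$, which defines an
isomorphic curve. It also multiplies the height by a constant and takes our box to
another family given by congruence conditions.

By Hasse--Minkowski, the classes to be counted are split over $\Q$. The local factors
outside $\Sigma$ equal $1$, and the bound follows.
\end{proof}

The spin cover of $G$ gives maps
$q_v\colon\rH^1(\Q_v,J[2])\to\rH^2(\Q_v,\mu_2)=\Z/2$. They vanish on split classes, and
at finite places they vanish only on those. For a global class, the sum of the $q_v$ is
zero. The commutator pairing of the spin cover on $J[2]$ is the Weil pairing. So $q_v$
is a quadratic form whose bilinear form is the local Tate pairing; see \cite[\S2]{PR}.

The groups $R_k$ are unconstrained at some places, so they may contain classes which
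are not split. We get around this by counting the dual Selmer group.

\begin{lem}\label{duality}
Fix a box, and a subgroup $L\subset\rH^1(\Q_2,J[2])$ with $\#L\le b_2^2$. Let $R$ be
the group of classes in $\rH^1(\Q,J[2])$ which lie in $L$ at $2$ and are Kummer outside
$\Sigma$. Then the proportion of $f$ in the box with $R\ne0$ is at most
\[
2^{m+1-g}\prod_{p\in\Sigma\setminus\{\infty\}}b_p .
\]
\end{lem}

\begin{proof}
Let $R^*$ be the dual Selmer group. Its classes lie in $L^\perp$ at $2$, vanish at the
other places of $\Sigma$, and are Kummer outside $\Sigma$. Let $b$ be the product of
the $b_p$ over the odd primes $p\in\Sigma$. The Greenberg--Wiles formula
\cite[Theorem~8.7.9]{NSW} gives
\[
\#R=\kappa\cdot\#R^*,\qquad\kappa=2^{m-g}\,b\,\#L/b_2 .
\]

By reciprocity, every class in $R^*$ has $q_2=0$. Let $z$ be the number of zeros of
$q_2$ on $L^\perp$. The radical of the Tate pairing on $L^\perp$ is contained in $L$.
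The usual bound for quadratic Gauss sums therefore gives
\[
2z\le\#L^\perp+(\#L^\perp\cdot\#L)^{1/2}=\frac{2^{2g}b_2^2}{\#L}+2^gb_2 .
\]
By Proposition~\ref{count}, the average of $\#R^*$ is at most $1+2z/(2^{g+m}b\,b_2)$.
So the average of $\#R$ is at most
\[
\kappa+\frac{2z\cdot\#L}{2^{2g}b_2^2}
\le1+\kappa+\frac{\#L}{2^gb_2}\le1+2^{m+1-g}\,b\,b_2 .
\]
Since $\#R\ge1$ always, the lemma follows.
\end{proof}

\subsection{The local conditions at $2$}

We identify $f$ with its vector of coefficients. The groups $L_k$ and the set $I(f)$
make sense for any $f\in\Z_2^{2g}$ with $\Delta\ne0$.

\begin{lem}\label{constant}
Outside a closed subset of $\Z_2^{2g}$ of measure zero, the groups $L_0$ and $L_1$ are
locally constant and have order at most $b_2^2$.
\end{lem}

\begin{proof}
The group $L_k$ is the image of $C_k=\rH^0(\Q_2,M[\frac12]/\lambda^kM)$ under the
boundary map. Suppose that $\rH^0(\Q_2,M)=0$. Then $C_k$ is finite, and
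\[
\#L_k\le\#(C_k/2)=\#C_k[2]\le b_2^2 .
\]
Each finite Galois module $M/\lambda^j$ is locally constant in $f$. Whether $C_k$ is
killed by $2^a$ can be read off from its $2^{a+1}$-torsion. So the condition
$\rH^0(\Q_2,M)=0$ is open, and $L_k$ is locally constant where it holds.

It remains to show that the set $B$ where $\rH^0(\Q_2,M)\ne0$ has measure zero. We work
on a small polydisc around some $f_0$ with $\Delta\ne0$. By \cite[Theorem~3.3]{BS}, the
module $D=\mathsf D_{\mathrm{pst}}(\rH^1(Y_f))$ is constant there, and its Hodge
filtration is given by an analytic period map $f\mapsto\Phi(f)$. The monodromy of the
family $Y_f$ has finite index in $\Sp_{2g}(\Z)$ \cite{AC}. Hence $\Phi$ has
Zariski-dense image in the Lagrangian Grassmannian \cite[Lemma~5.9]{BS}.

View $D$ and $D_0=\mathsf D_{\mathrm{pst}}(\rH^1(E_0))$ as $(\varphi,N,G_{K_2})$-modules.
The module $D_0$ is simple, because it has slope $\frac12$. The Hecke character of $E_0$
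has conductor $\lambda^3$, so inertia acts on $D_0$ through the whole group
$\langle[i]\rangle$. Hence $\operatorname{End}(D_0)=K_2$, and $\Hom(D_0,D)$ has
$K_2$-dimension at most $g$.

Let $\omega$ be a non-zero invariant differential on $E_0$; it is an eigenvector for
$[i]$. The vectors $h(\omega)$, for $h\in\Hom(D_0,D)$, form a $K_2$-subspace
$\Omega\subset K_2\otimes\rH^1_{\mathrm{dR}}(Y_{f_0})$ of dimension at most $g$. Also
$h(\omega)\ne0$ whenever $h\ne0$.

If $f\in B$, there is a non-zero $G_{K_2}$-map $V_2E_0\to V_2J$. So $K_2\otimes\Phi(f)$
meets $\Omega$ non-trivially. A general Lagrangian does not. Thus $B$ lies locally in
the zero set of a non-zero analytic function, and so it has measure zero.
\end{proof}

\begin{prop}[{Poonen and Stoll \cite[\S\S7--10]{PS}}]\label{ps}
Outside a closed subset of $\Z_2^{2g}$ of measure zero, the only torsion points in
$Y(\Q_2)$ are Weierstrass points. Outside the same subset, $I(f)$ and the map
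$J(\Q_2)/2\to\F_2^g$ are locally constant in suitable coordinates. The mean of $\#I(f)$
is at most $6g+9$. Near a model of $y^2+y=x^n+x+1$, the polynomial $f$ is irreducible
over $\Q_2$ and $\#I(f)=1$.
\end{prop}

Poonen and Stoll allow a term in $x^{n-1}$. Since $n$ is odd, a translation over $\Z_2$
removes it, and this preserves measures.

Consider a box which avoids the exceptional set and on which these data are constant.
There are $(1+\#I(f))b_2$ Kummer classes at $2$ which map into $I(f)\cup\{0\}$. Sum
Proposition~\ref{count} over these classes, and over all Kummer classes at the other
places of $\Sigma$. As in \cite{PS}, we find that (C) fails for a proportion at most
\begin{equation}\label{failC}
(1+\#I(f))\,2^{1-g}.
\end{equation}

\subsection{Discriminants}

\begin{lem}\label{disc}
\leavevmode
\begin{enumerate}
\item For odd $p$, the set of $f\in\Z_p^{2g}$ with $p^2\mid\Delta$ has measure at most
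$4/p^2$.
\item For an integer $P\ge2$, the set of $f\in\mathcal F_g$ with $p^2\mid\Delta$ for
some $p>P$ has upper density at most $4/P$.
\item Condition \textup{(G)} holds with density $1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) If $p^2\mid\Delta$, then one of three things happens. Either $f\bmod p$ is divisible
by the square of a polynomial of degree $\ge2$, or it has a triple root in $\F_p$, or
there is an $a\in\{0,\dots,p-1\}$ with $p\mid f'(a)$ and $p^2\mid f(a)$. These events
have measure at most $\sum_{e\ge2}p^{-e}$, $p^{-2}$ and $p^{-2}$ respectively.

(2) By (1), it suffices to show that the upper density tends to $0$ as $P\to\infty$.
For all monic polynomials of degree $n$ this follows from
\cite[Theorem~1.1 and \S4]{BSW}. There it is shown that the density of those with
$p^2\nmid\Delta$ for all $p>P$ is the product of the local densities. To deduce it for
$\mathcal F_g$, use the injection $(f,a)\mapsto f(x+a)$, where $f$ has height less than
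$h$ and $0\le a<h$. Its image is a positive proportion of the monic polynomials of
height $O(h)$.

(3) The Galois group is $S_n$ with density $1$, by Hilbert's irreducibility theorem. By
inclusion--exclusion and (1), an odd prime $p$ divides $\Delta$ exactly once with
probability at least $1/p-5/p^2$. These events are independent, and the sum of their
probabilities diverges.
\end{proof}

\subsection{Proof of Theorem~\ref{A}(1)}

\emph{Positive density.} Consider the $f$ which have one real root, lie in a small
$2$-adic residue class as in the last sentence of Proposition~\ref{ps}, and satisfy
$p^2\nmid\Delta$ for all odd $p\le P$. They form a finite union of boxes. By
Lemma~\ref{disc}(1), their density is at least some $c>0$ which does not depend on $P$.

Since $g\ge3$, at least half of them satisfy (C), by \eqref{failC}. By
Lemma~\ref{disc}, a subset of lower density at least $c/2-4/P$ satisfies (C) and (G)
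and has $p^2\nmid\Delta$ for every odd $p$.

For such $f$ we have $b_2=1$. So $C_k=0$, and hence $L_k=0$. We also have
$\rH^1(\R,J[2])=0$. Thus $R_k$ consists of elements of $\Sel_2(J)$ which vanish at $2$,
and so $R_k=0$ by (C). Taking $P$ large shows that $\mathcal G_g$ has positive lower
density.

\smallskip
\emph{The limit.} Fix $P\ge2$, and let $\Sigma$ consist of $\infty$ and the primes
$p\le P$. Up to a set of arbitrarily small density, $\mathcal F_g$ is a finite union of
boxes on which Lemma~\ref{constant} and Proposition~\ref{ps} apply and all their data
are constant. By \eqref{failC}, condition (C) fails with upper density at most
$(6g+10)2^{1-g}$.

We claim that
\begin{equation}\label{small}
2^m\prod_{p\le P}b_p\le2^{g/2}
\end{equation}
with probability tending to $1$ as $g\to\infty$. The number $\log_2b_p$ is less than
the number of irreducible factors of $f\bmod p$, counted with multiplicity. The mean of
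the latter is at most
\[
1+\sum_{e\le n}\frac{p^e}{e}\cdot\frac1{p^e-1}=O(\log n),
\]
so Markov's inequality deals with the $b_p$. At the real place, we may rescale so that
the $c_k$ are uniform in $[-1,1]$. Then $|c_n|\ge1/n$ with probability $1-1/n$. In that
case $m=O(\sqrt{n\log n})$ by the Erd\H os--Tur\'an inequality \cite{ET}. This proves
the claim.

Outside the set in Lemma~\ref{disc}(2), the group $R_k$ is contained in the group $R$
of Lemma~\ref{duality} for $L=L_k$. On a box satisfying \eqref{small}, that group is
non-zero for a proportion at most $2^{1-g/2}$. Altogether, the lower density of
$\mathcal G_g$ is at least $1-4/P-o(1)$ as $g\to\infty$. Since $P$ was arbitrary, it
tends to $1$. \qed

\end{document}
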